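\documentclass[reqno,11pt]{amsart}
\usepackage[letterpaper,hmargin=1.25in,vmargin=0.9in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{microtype}
\usepackage{mathtools}
\usepackage{amssymb}
\usepackage[unicode,hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\aff}{aff}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\title[The quantization constant]{On the quantization constant in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the term of order $1/n$ in the quantization constant of Euclidean $n$-space by showing that Zador's random-coding bound is optimal up to a factor $1-O(n^{-2}\log^2n)$. In particular, the simplex bound conjectured by Conway and Sloane holds up to the same factor. We prove that bound exactly, in every dimension, for periodic sets whose Delone cells contain their circumcenters. Both results come from averaging the permutation simplices of the Delone cells. We also solve the partial covering problem of Erd\H os, Few, and Rogers: as $n\to\infty$, the largest proportion of space covered by equal balls of density $\theta$ tends to $1-e^{-\theta}$.
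\end{abstract}

\maketitle

\section{Introduction}

Simplices that are fitted separately can be controlled together through their average. Xue~\cite[Section~4]{Xue2026} fits each permutation simplex of a lattice frame into its own translate of a convex body and averages over the permutations, obtaining a volume bound with harmonic coefficients. For Euclidean balls, the same paper uses the mean square of sums of frame vectors and the divergence theorem on the Voronoi cell~\cite[Section~5]{Xue2026}. Related dissections and permutation averages go back to Rogers~\cite{Rogers1958} and to Coxeter, Few, and Rogers~\cite{CFR1959}. We apply an analogous averaging to the Delone cells of a point set, each of which is inscribed in its own sphere, and obtain lower bounds for the quantization error.

In what follows, $n\ge2$ and $X\subset\R^n$ is a periodic set, that is, a union of $N$ distinct cosets of a full-rank lattice $\Lambda$. Its density is $\delta(X)=N/\det(\Lambda)$. Put
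$$D(X)=\frac1{\det(\Lambda)}\int_{\R^n/\Lambda}\dist(x,X)^2\,dx,\qquad G(X)=\frac1n\,\delta(X)^{2/n}D(X).$$
The \emph{quantization constant} is $G_n=\inf_XG(X)$. It governs the least mean squared error of vector quantizers with many points. Writing $\omega_n$ for the volume of the unit ball, we have Zador's bounds~\cite{Zador1982}
\begin{equation}\label{eq:zador}
    \frac1{(n+2)\,\omega_n^{2/n}}\le G_n\le Z_n:=\frac{\Gamma(1+2/n)}{n\,\omega_n^{2/n}}.
\end{equation}
The lower bound replaces the Voronoi cells by balls, and the upper bound uses independent random points. Their ratio is $1+(2-2\gamma+o(1))/n$, where $\gamma$ is Euler's constant. Thus $2\pi e\,nG_n=n+\log n+O(1)$, and the bounded term has, to our knowledge, remained undetermined. The same constant occurs in approximation by polytopes~\cite{HoehnerKur2021}; see also~\cite{GHK2026} for recent work on that subject. Ordentlich~\cite{Ordentlich2025} showed that lattices come within a factor $1+O(1/n)$ of the lower bound.

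Conway and Sloane~\cite{ConwaySloane1985} proposed a stronger lower bound. For a regular $n$-simplex, let $D_\triangle$ be the mean squared distance of its points to the nearest vertex. Let $\delta_\triangle$ be the sum of its vertex angles, measured as fractions of the full solid angle, divided by its volume. Their conjecture is
\begin{equation}\label{eq:cs}
    G_n\ge C_n:=\frac1n\,\delta_\triangle^{2/n}D_\triangle.
\end{equation}
For $n=2$ this is a theorem of Fejes T\'oth~\cite{FejesToth1959}, and for three-dimensional lattices it follows from the work of Barnes and Sloane~\cite{BarnesSloane1983}. Our first result closes the gap of order $1/n$ in~\eqref{eq:zador}.

\begin{theorem}\label{thm:main}
As $n\to\infty$,
$$G_n\ge\left(1-(8+o(1))\frac{\log^2n}{n^2}\right)Z_n.$$
Consequently,
$$2\pi e\,G_n=1+\frac{\log(\pi n)-2\gamma}{n}+O\left(\frac{\log^2n}{n^2}\right).$$
\end{theorem}

The lower bound in~\eqref{eq:zador} has $2$ in place of $2\gamma$. Hence no quantizer, lattice or otherwise, improves on random points at the order $1/n$. Section~\ref{sec:random} proves the theorem from an inequality between $D(X)$ and the lengths of the Delone edges, which is established in Section~\ref{sec:average}.

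The averaging argument also gives exact information about~\eqref{eq:cs}.

\begin{theorem}\label{thm:simplex}
For every $n$, one has $C_n\le Z_n$. If every Delone cell of $X$, of every dimension, contains its circumcenter, then $G(X)\ge C_n$.
\end{theorem}

Together, the two theorems give $G_n\ge(1-O(n^{-2}\log^2n))C_n$. We do not prove the exact inequality~\eqref{eq:cs} for arbitrary sets.

The comparison with random points extends to partial coverings. Let $u(X,r)$ be the proportion of space at distance more than $r$ from $X$, and put
$$u_n(\theta)=\inf\{u(X,r):\delta(X)\,\omega_nr^n=\theta\}.$$
Random points give $u_n(\theta)\le e^{-\theta}$. Erd\H os, Few, and Rogers~\cite{EFR1964} initiated the study of lower bounds and proved that $u_n(1)$ stays bounded away from zero, leaving open whether the random value is optimal. Hoehner and Kur~\cite{HoehnerKur2025} confirmed the spherical analogue for antipodal families with a restricted number of caps. In Section~\ref{sec:partial}, we answer the Euclidean question.

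\begin{theorem}\label{thm:partial}
For every $\theta>0$, one has $\lim_{n\to\infty}u_n(\theta)=e^{-\theta}$.
\end{theorem}

\section{Basic identities}\label{sec:basic}

We call all nonempty faces of the Delone decomposition of $X$ its \emph{cells}; they need not be simplices. For a $k$-dimensional cell $\sigma$, let $c_\sigma\in\aff\sigma$ be its circumcenter and $q_\sigma$ its squared circumradius. The dual Voronoi face $\sigma^*$ has dimension $n-k$ and lies in the affine subspace through $c_\sigma$ orthogonal to $\sigma$. Writing $s=s(y)=\dist(y,X)^2$, we have
$$s(y)=q_\sigma+|y-c_\sigma|^2\qquad(y\in\sigma^*).$$
For a $\Lambda$-periodic function $F(\sigma,y)$, define
$$M_k[F]=\frac1{\binom nk\det(\Lambda)}\sum_{\substack{\sigma\bmod\Lambda\\ \dim\sigma=k}}\vol_k(\sigma)\int_{\sigma^*}F(\sigma,y)\,dy,\qquad q_k=M_k[q_\sigma].$$
Thus $M_0$ is the average over space, and $D(X)=M_0[s]$. These weights are those of the mixed complex of Edelsbrunner~\cite{Edelsbrunner1999}.

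Write $\sigma\prec\tau$ if $\sigma$ is a facet of the $(k+1)$-dimensional cell $\tau$. Let $\nu$ be the inner unit normal of $\tau$ at $\sigma$, taken within $\aff\tau$. Then $c_\tau-c_\sigma=h\nu$ for a real number $h=h(\sigma,\tau)$. Put
$$\beta(\sigma,\tau)=\frac{h(\sigma,\tau)\vol_k(\sigma)}{(k+1)\vol_{k+1}(\tau)}.$$
The divergence theorem for the field $x-c_\tau$ gives $\sum_{\sigma\prec\tau}\beta(\sigma,\tau)=1$. All these weights are nonnegative exactly when $c_\tau\in\tau$.

\begin{proposition}\label{prop:step}
Let $0\le k<n$, and let $\chi_\sigma\in C^1[q_\sigma,\infty)$ depend periodically on the $k$-dimensional cell $\sigma$. Then
\begin{equation}\label{eq:step}
    M_k\left[\chi_\sigma(s)+\frac{2(s-q_\sigma)}{n-k}\chi_\sigma'(s)\right]
    =M_{k+1}\left[\sum_{\sigma\prec\tau}\beta(\sigma,\tau)\chi_\sigma(s)\right].
\end{equation}
Each $M_k$ is the mean with respect to a probability measure.
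\end{proposition}
\begin{proof}
On $\sigma^*$, the field $\chi_\sigma(s)(y-c_\sigma)$ has divergence $(n-k)\chi_\sigma+2(s-q_\sigma)\chi_\sigma'$. The facets of $\sigma^*$ are the faces $\tau^*$ with $\sigma\prec\tau$. The outer normal at $\tau^*$ is the vector $\nu$ above, and $\langle y-c_\sigma,\nu\rangle=h(\sigma,\tau)$ on $\tau^*$. Apply the divergence theorem, multiply by $\vol_k(\sigma)$, and sum over $\sigma$. The identity $(n-k)\binom nk=(k+1)\binom n{k+1}$ gives~\eqref{eq:step}. The choice $\chi_\sigma=1$ shows that $M_{k+1}[1]=M_k[1]$, and $M_0[1]=1$.
\end{proof}

\begin{proposition}\label{prop:cones}
Put $\pi_k=2(n-k+1)/(n(n+1))$ for $1\le k\le n$. Then
\begin{equation}\label{eq:cones}
    M_1[s^{-n/2}]=\omega_n\delta(X),\qquad D(X)=\frac n{n+2}M_1[s],\qquad M_1[s]=\sum_{k=1}^n\pi_kq_k.
\end{equation}
\end{proposition}
\begin{proof}
The Voronoi cell of $v\in X$ is divided into the cones $\conv(\{v\}\cup\sigma^*)$ over the edges $\sigma$ at $v$. Such a cone has volume $\vol_1(\sigma)\vol_{n-1}(\sigma^*)/(2n)$. Hence a uniform point of $\R^n/\Lambda$ can be written as
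\begin{equation}\label{eq:radial}
    x=v+U^{1/n}(y-v),
\end{equation}
where $(\sigma,y)$ has the law defining $M_1$, the point $v$ is a random endpoint of $\sigma$, and $U$ is independent and uniform on $[0,1]$. This gives the second identity. The volume of a cone times the mean of $s^{-n/2}$ on its base is the volume of the corresponding sector of the unit ball. Summing over the cones gives the first identity.

The choice $\chi_\sigma(s)=s$ in~\eqref{eq:step} gives
$$M_k[s]=\frac2{n-k+2}\,q_k+\frac{n-k}{n-k+2}\,M_{k+1}[s].$$
Since $M_n[s]=q_n$, iteration proves the third identity.
\end{proof}

\section{Averages of permutation simplices}\label{sec:average}

A \emph{flag} of a $k$-dimensional cell $\tau$ is a chain $\Phi=(\sigma_0\prec\cdots\prec\sigma_k=\tau)$. The vectors $e_j=c_{\sigma_j}-c_{\sigma_{j-1}}$ are mutually orthogonal, and we call
$$\Delta_\Phi=c_{\sigma_0}+\conv\{0,e_1,e_1+e_2,\ldots,e_1+\cdots+e_k\}$$
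the \emph{permutation simplex} of $\Phi$. When $\tau$ is a simplex, the flags correspond to the permutations of its vertices. The signed volume of $\Delta_\Phi$ is $w(\Phi)\vol_k(\tau)$, where
$$w(\Phi)=\prod_{j=1}^k\beta(\sigma_{j-1},\sigma_j),\qquad \sum_\Phi w(\Phi)=1.$$
Signed dissections of this kind were used to study the quantization error in~\cite{EGMN2017}.

\subsection{An edge inequality}

The number $4q_1$ is the $M_1$-mean of the squared lengths of the Delone edges. With $H_j=1+1/2+\cdots+1/j$, put
$$b_n=\frac{n+3-2H_{n+2}}{n+1}\in(0,1).$$

\begin{theorem}\label{thm:edge}
For every periodic set $X$, the numbers
$$a_k=\frac2{k(k+1)}\sum_{j=1}^k(j+1)q_j\qquad(1\le k\le n)$$
are nondecreasing, and
\begin{equation}\label{eq:edge}
    D(X)\ge2b_nq_1.
\end{equation}
\end{theorem}

No assumption on the signs of the weights is made here. The following lemma evaluates the relevant signed average exactly, and only then uses the sphere in which the cell is inscribed.

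\begin{lemma}\label{lem:average}
For a $k$-dimensional cell $\tau$, let $I(\tau)$ be the mean of $q_\tau-|x-c_\tau|^2$ over $x\in\tau$. Then
\begin{equation}\label{eq:average}
    2\sum_\Phi w(\Phi)\sum_{j=1}^k(j+1)q_{\sigma_j}=(k+1)(k+2)I(\tau)\le(k+1)^2q_\tau.
\end{equation}
\end{lemma}
\begin{proof}
On a facet $\sigma$ of $\tau$, we have $q_\tau-|x-c_\tau|^2=q_\sigma-|x-c_\sigma|^2$. The divergence theorem for the field $|x-c_\tau|^2(x-c_\tau)$ therefore gives
$$q_\tau-I(\tau)=\frac k{k+2}\sum_{\sigma\prec\tau}\beta(\sigma,\tau)\bigl(q_\tau-I(\sigma)\bigr).$$
Equivalently,
$$(k+1)(k+2)I(\tau)=2(k+1)q_\tau+\sum_{\sigma\prec\tau}\beta(\sigma,\tau)\,k(k+1)I(\sigma).$$
Since $I$ vanishes on vertices, induction proves the identity.

For the inequality, triangulate $\tau$ without new vertices. A simplex of this triangulation has vertices $c_\tau+p_0,\ldots,c_\tau+p_k$ with $|p_i|^2=q_\tau$. The mean of $|x-c_\tau|^2$ over it is
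$$\frac1{(k+1)(k+2)}\left(\sum_i|p_i|^2+\Bigl|\sum_ip_i\Bigr|^2\right)\ge\frac{q_\tau}{k+2}.$$
Hence $I(\tau)\le(k+1)q_\tau/(k+2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:edge}]
Repeated use of~\eqref{eq:step}, with functions $\chi_\sigma$ independent of $s$, gives
\begin{equation}\label{eq:marginal}
    M_k\left[\sum_\Phi w(\Phi)q_{\sigma_j}\right]=q_j\qquad(j\le k).
\end{equation}
Since $M_k$ is positive, we may apply it to~\eqref{eq:average}. With $\alpha_k=(k+1)q_k/k$, the result is $a_k\le\alpha_k$. The definition of $a_k$ gives $a_1=\alpha_1$ and
\begin{equation}\label{eq:increments}
    \alpha_k=a_k+\frac{k-1}2(a_k-a_{k-1})\qquad(k\ge2).
\end{equation}
Thus $a_k\ge a_{k-1}$, and $\alpha_k\ge a_1=2q_1$ for all $k$. By~\eqref{eq:cones},
\begin{equation*}
    D(X)\ge\frac{4q_1}{(n+1)(n+2)}\sum_{k=1}^n\frac{(n-k+1)k}{k+1}=2b_nq_1.\qedhere
\end{equation*}
\end{proof}

\subsection{The simplex bound}

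When the weights are nonnegative, convex functions can be averaged as well. Let $U_1,\ldots,U_{n-1}$ be independent and uniform on $[0,1]$. Put $W_k=U_k^{2/(n-k)}$ for $k<n$, put $W_n=0$, and define
$$A_k=W_1\cdots W_{k-1},\qquad V_k=A_k-A_{k+1},\qquad S=\sum_{k=1}^n\frac k{k+1}V_k=\sum_{k=1}^n\frac{A_k}{k(k+1)}.$$
Then $\E V_k=\pi_k$. For a flag of an $n$-dimensional cell, $\sum_kq_{\sigma_k}V_k$ is distributed as the squared distance from $c_{\sigma_0}$ to a uniform point of the opposite facet of $\Delta_\Phi$. This follows by writing that facet as an iterated cone with apexes $c_{\sigma_1},\ldots,c_{\sigma_{n-1}}$.

A regular simplex of edge length $\sqrt2$ is divided into congruent permutation simplices with $q_{\sigma_k}=k/(k+1)$. In each of them, $c_{\sigma_0}$ is the nearest vertex. The cone computations in Proposition~\ref{prop:cones} give
\begin{equation}\label{eq:model}
    \omega_n\delta_\triangle=\E S^{-n/2},\qquad D_\triangle=\frac n{n+2}\,\E S.
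\end{equation}

\begin{lemma}\label{lem:monotone}
For every nondecreasing function $F$, the numbers $\E[V_kF(S)]/\pi_k$ are nondecreasing in $k$.
\end{lemma}
\begin{proof}
Fix $k<n$ and write $A_{k+1}=A_kx^2$ and $A_{k+2}=A_ky^2$. The pair $(x,y)$ is independent of the variables $W_j$ with $j\ne k,k+1$. When these are fixed, $S$ is nondecreasing in $x$ and $y$. Moreover,
$$V_k=A_k(1-x^2),\qquad V_{k+1}=A_k(x^2-y^2).$$
It therefore suffices to show that the law of $(x,y)$ weighted by $x^2-y^2$ stochastically dominates the law weighted by $1-x^2$.

For fixed $y$, the ratio $(x^2-y^2)/(1-x^2)$ increases with $x$, so the conditional laws of $x$ are ordered as required. This settles the case $k=n-1$, in which $y=0$. For $k\le n-2$, the density of $(x,y)$ is proportional to $y^{n-k-2}$ on $0\le y\le x\le1$. Under the weight $1-x^2$, the conditional law of $x$ is the restriction of a fixed measure to $[y,1]$, so it increases stochastically with $y$. Finally, the ratio of the two marginal densities of $y$ is proportional to
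$$\frac{\int_y^1(x^2-y^2)\,dx}{\int_y^1(1-x^2)\,dx}=\frac{1+2y}{2+y},$$
which is increasing. These three facts give the domination.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simplex}]
We begin with the second assertion. Scale $X$ so that $\delta(X)=\delta_\triangle$. Put $f(s)=s+\lambda s^{-n/2}$, where $\lambda>0$ is chosen so that $\E[Sf'(S)]=0$. By~\eqref{eq:cones} and~\eqref{eq:model}, it suffices to prove $M_1[f(s)]\ge\E f(S)$.

Set $f_\sigma=f$ for every edge $\sigma$. For $\dim\sigma=k$ and $\dim\tau=k+1$, define recursively
$$\chi_\sigma(s)=\E f_\sigma\bigl(q_\sigma+W_k(s-q_\sigma)\bigr),\qquad f_\tau=\sum_{\sigma\prec\tau}\beta(\sigma,\tau)\chi_\sigma.$$
Integration by parts in $U_k$ gives $\chi_\sigma+2(s-q_\sigma)\chi_\sigma'/(n-k)=f_\sigma$. Thus~\eqref{eq:step} says that $M_k[f_\sigma(s)]=M_{k+1}[f_\tau(s)]$, and
$$M_1[f(s)]=M_n\left[\sum_\Phi w(\Phi)\,\E f\Bigl(\sum_{k=1}^nq_{\sigma_k}V_k\Bigr)\right].$$
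By hypothesis, all $w(\Phi)$ are nonnegative. Bounding the convex function $f$ by its tangent at $S$ and using~\eqref{eq:marginal}, we obtain
\begin{equation}\label{eq:tangent}
    M_1[f(s)]\ge\E f(S)+\sum_{k=1}^ng_k\alpha_k,\qquad g_k=\frac k{k+1}\pi_kz_k,\quad z_k=\frac{\E[V_kf'(S)]}{\pi_k}.
\end{equation}
Here $\sum_kg_k=\E[Sf'(S)]=0$, so~\eqref{eq:increments} gives
$$\sum_{k=1}^ng_k\alpha_k=\sum_{k=2}^n(a_k-a_{k-1})\left(\frac{k+1}2g_k+\sum_{j>k}g_j\right).$$
The numbers $z_k$ are nondecreasing by Lemma~\ref{lem:monotone}. If $z_k\ge0$, the last bracket is therefore nonnegative. If $z_k<0$, then $g_j\le\pi_kz_k/2\le g_k/2$ for $j<k$, and the bracket equals $(k-1)g_k/2-\sum_{j<k}g_j\ge0$. Theorem~\ref{thm:edge} now gives $\sum_kg_k\alpha_k\ge0$, as required.

For the first assertion, regard $Y=(n/2)\log S$ as a function of the independent variables $\xi_k=\log U_k$. Since $A_1\ge\cdots\ge A_n$,
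$$0\le\frac{\partial Y}{\partial\xi_k}=\frac n{(n-k)S}\sum_{j>k}\frac{A_j}{j(j+1)}\le\frac{n+1}{n-k}\sum_{j=k+1}^n\frac1{j(j+1)}=\frac1{k+1}.$$
Given $\xi_1,\ldots,\xi_{k-1}$, let $\psi(\xi_k)$ be the $k$th martingale difference of $Y$. Both $\psi$ and $(\xi_k+1)/(k+1)-\psi$ are nondecreasing and have mean zero. The tangent inequality and Chebyshev's inequality for monotone functions give $\E F(\psi)\le\E F((\xi_k+1)/(k+1))$ for every convex $F$. Hence, for $p>-2$,
$$\E e^{p(Y-\E Y)}\le\prod_{k=1}^\infty\frac{e^{p/(k+1)}}{1+p/(k+1)}=\Gamma(2+p)e^{(\gamma-1)p},$$
where we used that every factor is at least one. The choices $p=2/n$ and $p=-1$ yield $\E S\,(\E S^{-n/2})^{2/n}\le\Gamma(2+2/n)$. By~\eqref{eq:model}, this is $C_n\le Z_n$.
\end{proof}

\section{Comparison with random sets}\label{sec:random}

We prove Theorem~\ref{thm:main} by letting the points of $X$ perform independent Brownian motions, in the spirit of Slepian's interpolation~\cite{Slepian1962}. The edge inequality shows that the error grows at rate $O(\log n)$. After a time of order $n^{-2}\log n$, it is essentially as large as for independent uniform points.

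For a smooth nondecreasing function $\varphi:[0,\infty)\to[0,\infty)$ with bounded derivative, put
$$D_\varphi(X)=M_0[\varphi(s)],\qquad J_\varphi(X)=M_1\left[\varphi'(s)\left(1-\frac s{2q_\sigma}\right)\right].$$
Scale $X$ so that $\delta(X)=1/\omega_n$. For a large integer $L$, write $X$ as a union of cosets $v_i+L\Lambda$. Let $X_t$ be obtained by adding independent centered Gaussian vectors with covariance $2tI_n$ to the points $v_i$. In this section, $\varepsilon_L$ denotes quantities that tend to zero as $L\to\infty$, with $n$, $X$, and $\varphi$ fixed.

The first lemma uses the second derivatives of the quantization error, which are classical for $\varphi(s)=s$; see~\cite{Pollard1982}.

\begin{lemma}\label{lem:drift}
Let $A\in\R$ and $B\ge0$. Suppose that $J_\varphi\le A+BD_\varphi$ for all periodic sets of density $1/\omega_n$. Then $m(t)=\E D_\varphi(X_t)$ is continuous and satisfies
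$$m'(t)\le2n\bigl(A+Bm(t)\bigr)+\varepsilon_L$$
uniformly for $0<t\le1$.
\end{lemma}
\begin{proof}
Regard $D_\varphi$ as a function of the points $v_i\in\R^n/L\Lambda$. Locally, its integrand is a minimum of finitely many smooth functions with uniformly bounded Hessians. Hence $D_\varphi$ is semiconcave, and its distributional Laplacian is a measure with nonpositive singular part. The combinatorial type of the Voronoi tiling is determined locally by the signs of finitely many polynomials. It is therefore locally constant on an open set of full measure, on which $D_\varphi$ is smooth. There,
$$\nabla_vD_\varphi=\frac2{\det(L\Lambda)}\int_{v^*}\varphi'(s)(v-x)\,dx\qquad(v=v_i),$$
where $v^*$ is the Voronoi cell of $v$.

Take the divergence in $v$ and sum over $i$. Differentiation of the integrand contributes
$$M_0[2n\varphi'(s)+4s\varphi''(s)]=2nM_1[\varphi'(s)],$$
by~\eqref{eq:step}. Now let $\sigma=[v,v']$ be an edge joining different cosets. When $v$ moves with velocity $e$, the facet $\sigma^*$ has outer normal velocity $\langle x-v,e\rangle/|v-v'|$ at $x$. Each endpoint of $\sigma$ thus contributes
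$$-\frac2{\det(L\Lambda)}\int_{\sigma^*}\frac{s\,\varphi'(s)}{|v-v'|}\,dx.$$
Since $|v-v'|^2=4q_\sigma$, we obtain
\begin{equation}\label{eq:laplacian}
    \sum_i\Delta_{v_i}D_\varphi=2nJ_\varphi
\end{equation}
whenever no edge joins two points of one coset. The facet of an edge within one coset moves rigidly with $v$, and its contribution is again nonpositive. Hence the left-hand side of~\eqref{eq:laplacian} is at most $2n\sup\varphi'$ in all cases.

An edge within one coset requires an empty ball of radius at least a fixed multiple of $L$. For large $L$, one of the $L^nN$ Gaussian vectors must then have length at least a fixed multiple of $L$. This has probability $\varepsilon_L$, uniformly for $t\le1$. The heat equation and~\eqref{eq:laplacian} give the assertion.
\end{proof}

\begin{lemma}\label{lem:mixing}
For fixed $t>0$, uniformly for bounded $r>0$,
$$\E u(X_t,r)\ge e^{-r^n}-\frac{r^n}2\left(1+\frac{nt}{r^2}\right)^{-n/2}-\varepsilon_L.$$
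\end{lemma}
\begin{proof}
Let $B_r$ be the ball of radius $r$ about the origin, and let $p$ be the convolution of its indicator function with the Gaussian density of covariance $2tI_n$. For large $L$, the $i$th coset of $X_t$ meets $x+B_r$ with probability $p_i(x)=\sum_{\lambda\in L\Lambda}p(x-v_i-\lambda)$. Since $0\le e^{-a}-(1-a)\le a^2/2$ on $[0,1]$, the probability that no coset does so is
$$\prod_i\bigl(1-p_i(x)\bigr)\ge\exp\Bigl(-\sum_ip_i(x)\Bigr)-\frac12\sum_ip_i(x)^2.$$
The average of $\sum_ip_i(x)$ over $x$ is $r^n$. By Jensen's inequality, the first term on the right has average at least $e^{-r^n}$. The average of $\sum_ip_i(x)^2$ is
$$\frac1{\omega_n}\sum_{\lambda\in L\Lambda}\int_{\R^n}p(x)p(x-\lambda)\,dx=\frac1{\omega_n}\,\E\vol_n\bigl(B_r\cap(B_r+z)\bigr)+\varepsilon_L,$$
where $z$ is Gaussian with covariance $4tI_n$. When nonempty, the intersection lies in a ball of squared radius $r^2-|z|^2/4$. Its expected volume is therefore at most
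\begin{equation*}
    \omega_nr^n\,\E e^{-n|z|^2/(8r^2)}=\omega_nr^n\left(1+\frac{nt}{r^2}\right)^{-n/2}.\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\varphi(s)=s$. For every periodic set of density $1/\omega_n$, the first identity in~\eqref{eq:cones} and Jensen's inequality give $M_1[\sqrt s]\ge1$. By the Cauchy--Schwarz inequality and~\eqref{eq:edge},
$$M_1\left[\frac s{2q_\sigma}\right]\ge\frac{M_1[\sqrt s]^2}{2q_1}\ge\frac{b_n}D\ge b_n(2-D).$$
Lemma~\ref{lem:drift} therefore gives
$$m'(t)\le2n(1-b_n)+2nb_n\bigl(m(t)-1\bigr)+\varepsilon_L.$$
With our normalization, $G(X)/Z_n=D(X)/\Gamma(1+2/n)$. We may thus assume that $m(0)=D(X)\le\Gamma(1+2/n)\le1$. Since $2n(1-b_n)\le4\log(n+2)$, Gronwall's inequality yields
\begin{equation}\label{eq:upper}
    m(t)\le D(X)+4te^{2nt}\log(n+2)+\varepsilon_L.
\end{equation}

Put $t=2n^{-2}\log n$ and $R=(\log n)^{1/n}$. Integrating Lemma~\ref{lem:mixing} over $s=r^2\le R^2$ gives
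$$m(t)\ge\int_0^{R^2}e^{-s^{n/2}}\,ds-\frac{R^{n+2}}{n+2}\left(1+\frac{nt}{R^2}\right)^{-n/2}-\varepsilon_L.$$
The integral over $[0,\infty)$ equals $\Gamma(1+2/n)$, and for $n\ge3$ the omitted part is at most $2/n^2$. Also $(1+nt/R^2)^{-n/2}=(1+o(1))/n$. Comparing with~\eqref{eq:upper} and letting $L\to\infty$, we obtain
$$D(X)\ge\Gamma(1+2/n)-(8+o(1))\frac{\log^2n}{n^2},$$
uniformly in $X$. This proves the first assertion. The second follows from~\eqref{eq:zador} and Stirling's formula, which gives
\begin{equation*}
    2\pi e\,Z_n=(\pi n)^{1/n}\left(1-\frac{2\gamma}n+O(n^{-2})\right).\qedhere
\end{equation*}
\end{proof}

\section{Allowing other distortion functions}\label{sec:partial}

We now take $\varphi$ close to a step function. For an edge $\sigma=[v,v']$ and $y\in\sigma^*$,
\begin{equation}\label{eq:angle}
    \langle v-y,v'-y\rangle=s-2q_\sigma.
\end{equation}
The integrand of $J_\varphi$ is thus positive only where the edge subtends an obtuse angle. The edge inequality controls these angles after averaging over all radii. At a single radius, we use the following weaker estimate.

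\begin{lemma}\label{lem:obtuse}
Fix $\Theta>0$ and $0<\eta<1$. Suppose that $\delta(X)\omega_nR^n\le\Theta$, and let $O$ be the set of points $x$ for which there are $v,v'\in X$ with
$$|v-x|\le R,\qquad |v'-x|\le R,\qquad \langle v-x,v'-x\rangle\le-\eta R^2.$$
As $n\to\infty$, the proportion of space occupied by $O$ tends to zero, uniformly in $X$ and $R$.
\end{lemma}
\begin{proof}
Scale so that $R=1$, and put $b=(1-\eta)/2$ and $\epsilon=n^{-1/4}$. For each $x\in O$, choose such a pair measurably. Its midpoint $c$ satisfies $|c-x|^2\le b$.

Let $x$ be uniform modulo $\Lambda$, let $\zeta$ be independent and uniform in the ball of radius $\sqrt\eta$ about the origin, and put $z=x+\zeta$. Given $x\in O$, Chebyshev's inequality shows that, with probability at least $1-2n^{-1/2}$, the inner products of $\zeta$ with $v-x$ and $v'-x$ are at most $\epsilon$ in absolute value. In that case,
\begin{equation}\label{eq:candidates}
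    \max\{|v-z|^2,|v'-z|^2\}\le1+\eta+2\epsilon,\qquad \left|\frac{bz+\eta c}{b+\eta}-x\right|^2\le\frac{b\eta}{b+\eta}+\epsilon.
\end{equation}
The point $z$ is also uniform. By Markov's inequality, except with probability $\Theta/n$, at most $n(1+\eta+2\epsilon)^{n/2}$ points of $X$ satisfy the first condition in~\eqref{eq:candidates}. Given such a point $z$, the point $x$ is uniform in the ball of radius $\sqrt\eta$ about $z$. The probability that~\eqref{eq:candidates} holds for some pair is then at most
$$n^2(1+\eta+2\epsilon)^n\left(\frac{1-\eta}{1+\eta}+\frac\epsilon\eta\right)^{n/2}=n^2\bigl(1-\eta^2+o(1)\bigr)^{n/2}.$$
All three probabilities tend to zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:partial}]
For $N$ independent uniform points in a large torus and balls of density $\theta$, the expected uncovered proportion is $(1-\theta/N)^N$. Hence $u_n(\theta)\le e^{-\theta}$.

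For the lower bound, fix $\theta'>\theta$, $T>0$, and $0<\eta<1$. Put $r=\theta^{1/n}$ and $R=(\theta')^{1/n}$. Let $\varphi(s)=\psi(s^{n/2})$, where $\psi$ is a fixed smooth nondecreasing function equal to zero on $[0,\theta]$ and to one on $[\theta',\infty)$. Then $\varphi'$ is supported in $[r^2,R^2]$ and is at most $Kn$, where $K$ depends only on $\theta$, $\theta'$, and $\psi$.

Consider any periodic set of density $1/\omega_n$. Call $(\sigma,y)$ \emph{exceptional} if $r^2\le s\le R^2$ and $2q_\sigma>(1+\eta)s$. Suppose that $(\sigma,y)$ is exceptional and $U\ge1/2$ in~\eqref{eq:radial}. Then $|x-y|\le R/n$. For large $n$, \eqref{eq:angle} shows that $x$ lies in the set $O$ of Lemma~\ref{lem:obtuse} with radius $(1+1/n)R$ and parameters $e\theta'$ and $\eta/2$. Thus the exceptional pairs have $M_1$-probability $o(1)$, uniformly over these sets. On the support of $\varphi'$, the factor $1-s/(2q_\sigma)$ is at most one for exceptional pairs and at most $\eta$ for all others. Consequently,
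$$J_\varphi\le Kn(\eta+o(1)).$$

Now let $\delta(X)=1/\omega_n$, and note that $u(X,r)\ge D_\varphi(X)$ and $D_\varphi(X_t)\ge u(X_t,R)$. Apply Lemmas~\ref{lem:drift} and~\ref{lem:mixing} with $t=T/n^2$, and let $L\to\infty$. This gives
$$u(X,r)\ge e^{-\theta'}-\frac{\theta'}2\left(1+\frac T{nR^2}\right)^{-n/2}-2KT(\eta+o(1)).$$
It follows that
$$\liminf_{n\to\infty}u_n(\theta)\ge e^{-\theta'}-\frac{\theta'}2e^{-T/2}-2KT\eta.$$
Let $\eta\to0$, then $T\to\infty$, and finally $\theta'\downarrow\theta$.
\end{proof}

The hypothesis on circumcenters in Theorem~\ref{thm:simplex} was used only in the tangent estimate~\eqref{eq:tangent}. Every other step of that proof holds with signed weights. The exact conjecture, and the true size of the error in Theorem~\ref{thm:main}, remain open.

\begin{question}\label{question:final}
Does~\eqref{eq:tangent} hold for every periodic set of density $\delta_\triangle$? Can the factor in Theorem~\ref{thm:main} be improved to $1-O(n^{-2})$?
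\end{question}

A positive answer to the first question would prove the Conway--Sloane conjecture in every dimension. The second would determine $G_n$ up to an additive error $O(n^{-2})$.

\begin{thebibliography}{99}

\bibitem{BarnesSloane1983}
E.~S. Barnes and N.~J.~A. Sloane, \emph{The optimal lattice quantizer in three dimensions}, SIAM J. Algebraic Discrete Methods \textbf{4} (1983), 30--41.

\bibitem{ConwaySloane1985}
J.~H. Conway and N.~J.~A. Sloane, \emph{A lower bound on the average error of vector quantizers}, IEEE Trans. Inform. Theory \textbf{31} (1985), 106--109.

\bibitem{CFR1959}
H.~S.~M. Coxeter, L. Few, and C.~A. Rogers, \emph{Covering space with equal spheres}, Mathematika \textbf{6} (1959), 147--157.

\bibitem{Edelsbrunner1999}
H. Edelsbrunner, \emph{Deformable smooth surface design}, Discrete Comput. Geom. \textbf{21} (1999), 87--115.

\bibitem{EGMN2017}
H. Edelsbrunner, A. Glazyrin, O.~R. Musin, and A. Nikitenko, \emph{The Voronoi functional is maximized by the Delaunay triangulation in the plane}, Combinatorica \textbf{37} (2017), 887--910.

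\bibitem{EFR1964}
P. Erd\H os, L. Few, and C.~A. Rogers, \emph{The amount of overlapping in partial coverings of space by equal spheres}, Mathematika \textbf{11} (1964), 171--184.

\bibitem{FejesToth1959}
L. Fejes T\'oth, \emph{Sur la repr\'esentation d'une population infinie par un nombre fini d'\'el\'ements}, Acta Math. Acad. Sci. Hungar. \textbf{10} (1959), 299--304.

\bibitem{GHK2026}
Y. Gorodzha, S. Hoehner, and G. Kur, \emph{Approximating the Euclidean ball by polytopes: surprising rates in high dimensions}, arXiv:2610.34651 (2026).

\bibitem{HoehnerKur2021}
S. Hoehner and G. Kur, \emph{A concentration inequality for random polytopes, Dirichlet--Voronoi tiling numbers and the geometric balls and bins problem}, Discrete Comput. Geom. \textbf{65} (2021), 730--763.

\bibitem{HoehnerKur2025}
S. Hoehner and G. Kur, \emph{On the optimality of random partial sphere coverings in high dimensions}, arXiv preprint (2025).

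\bibitem{Ordentlich2025}
O. Ordentlich, \emph{The Voronoi spherical CDF for lattices and linear codes: new bounds for quantization and coding}, arXiv preprint (2025).

\bibitem{Pollard1982}
D. Pollard, \emph{A central limit theorem for $k$-means clustering}, Ann. Probab. \textbf{10} (1982), 919--926.

\bibitem{Rogers1958}
C.~A. Rogers, \emph{The packing of equal spheres}, Proc. London Math. Soc. (3) \textbf{8} (1958), 609--620.

\bibitem{Slepian1962}
D. Slepian, \emph{The one-sided barrier problem for Gaussian noise}, Bell System Tech. J. \textbf{41} (1962), 463--501.

\bibitem{Xue2026}
F. Xue, \emph{On $\kappa$-covering minima}, arXiv:2610.39034 (2026).

\bibitem{Zador1982}
P.~L. Zador, \emph{Asymptotic quantization error of continuous signals and the quantization dimension}, IEEE Trans. Inform. Theory \textbf{28} (1982), 139--149.

\end{thebibliography}

\end{document}
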